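\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\HS}{\mathrm{HS}}

\title{Stable scaling limit for the quantum dynamics\\ of power-law random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Schr\"odinger evolution on $\Z^d$ generated by a power-law random band matrix, whose independent Gaussian entries have variances decaying like $|x-y|^{-d-\alpha}$. Any bounded ergodic operator of finite range may be added to it. For $0<\alpha<1$ we show that the position of the particle at time $t$, divided by $t^{1/\alpha}$, converges to a mixture of symmetric $\alpha$-stable laws whose scale is given by the exact density of states. The band width and the disorder are fixed and arbitrary, the volume is infinite, and no average over the disorder is taken. In dimension one this proves the conjectured spreading law for all exponents in the predicted metallic phase. The proof iterates the subordination property of Gaussian perturbations over all length scales.
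\end{abstract}

\section{Introduction and statement of results}

\subsection{Introduction}

We consider random Hermitian operators
\begin{equation}\label{eq:H}
H=M+W
\end{equation}
on $\ell^2(\Z^d)$, where $M$ is ergodic and of finite range, and $W$ is an independent Gaussian perturbation with $\E|W_{xy}|^2$ of order $|x-y|^{-d-\alpha}$. Our goal is to describe the position distribution $|\psi_t(x)|^2$ of the wave function $\psi_t=e^{-itH}\psi$ as $t\to\infty$, while the law of $H$ stays fixed.

If $M=0$, $d=1$, and the variances are proportional to $(1+|x-y|/b)^{-1-\alpha}$, then \eqref{eq:H} is the power-law random band matrix of band width $b$, introduced by Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS}. They predicted a metallic phase for $0<\alpha<1$ and localization for $\alpha>1$, in agreement with the resonance counting of Levitov \cite{Lev}. Their analysis leads to the conjecture that in the metallic phase a wave packet spreads over distances of order $t^{1/\alpha}$, like a classical L\'evy flight; see \cite[Section 1]{FYY}. This is the long-range counterpart of the quantum diffusion conjecture for the Anderson model.

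The derivations of such classical laws from static disorder that we know of involve a parameter which tends to a limit together with the time. In \cite{ESY} the coupling constant tends to zero, and in \cite{EK,EKYY,YY} the band width tends to infinity. The result closest to ours is due to Fan, Yang and Yin \cite{FYY}. They prove delocalization and quantum diffusion estimates for the Green function of $N\times N$ power-law band matrices, assuming $b\ge N^{\varepsilon}$ when $\alpha\geq 0$. This covers times up to a fixed power of the band width. At fixed coupling, diffusion is known for potentials that fluctuate in time \cite{KS}. For the Anderson model at fixed weak disorder, the preprint \cite{OAI} addresses the spectral type.

We prove the conjecture for $0<\alpha<1$, in every dimension and for every band width, and we identify the limit law. The method starts from the observation, used by Claeys, Kuijlaars, Liechty and Wang \cite{CKLW} to propagate local spectral information, that a Gaussian perturbation acts as a shift of the spectral parameter. We explain this in Section \ref{sec:idea}.

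\subsection{The operator and its density of states}

The precise conditions on the two terms in \eqref{eq:H} are as follows.

\begin{assumption}\label{ass:W}
The entries $W_{xy}=\overline{W_{yx}}$ are centered Gaussian variables, independent up to this symmetry, with $\E|W_{xy}|^2=s(x-y)$. Either they are all real (the real case), or the off-diagonal ones have independent real and imaginary parts of equal variance (the complex case). The function $s:\Z^d\to(0,\infty)$ is even, and for some $\alpha>0$,
\begin{equation}\label{eq:s}
\lim_{|x|\to\infty}|x|^{d+\alpha}s(x)=s_\infty\in(0,\infty).
\end{equation}
\end{assumption}

\begin{assumption}\label{ass:M}
The Hermitian matrix $M$ is independent of $W$, and its law is stationary and ergodic under translations. There is a constant $C_M$ such that $|M_{xy}|\le C_M$ for all $x,y$, and $M_{xy}=0$ if $|x-y|>C_M$.
\end{assumption}

For example, $M$ can be zero, or the discrete Laplacian plus a bounded i.i.d.\ or quasi-periodic potential of any strength. Since $W$ is mixing, the pair $(M,W)$ is ergodic.

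Almost surely $H$ is essentially self-adjoint on the finitely supported vectors, see Appendix \ref{sec:sa}. For $z=E+i\eta$ with $\eta>0$ we write
\[
G(z)=(H-z)^{-1},\qquad f_x(z)=\im G_{xx}(z),
\]
and for an operator $A$ we put $\im A=(A-A^*)/(2i)$. The spectral measure of a vector $\psi$ is denoted by $\mu_\psi$. We have $G_{00}=(W_{00}-\zeta)^{-1}$ with $\im\zeta>0$ and $\zeta$ independent of $W_{00}$, so $\E f_0(z)$ is bounded \cite{Weg}. Hence
\[
\E\,\mu_{\delta_0}(dE)=\rho(E)\,dE
\]
for a bounded Borel function $\rho$, the density of states. Almost surely, the operator $\rho(H)$ does not depend on the version of $\rho$. We will see in Proposition \ref{prop:moments} that $\rho>0$ almost everywhere if $\alpha<d$.

\subsection{Scaling limit of the dynamics}

Let $X$ be the position operator. For $\theta>0$ let $\mathcal K_\theta$ be the stable density on $\R^d$ with Fourier transform $e^{-\theta|\xi|^\alpha}$, and put
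\begin{equation}\label{eq:cstar}
c_*=2\pi s_\infty\int_{\R^d}\frac{1-\cos u_1}{|u|^{d+\alpha}}\,du .
\end{equation}
The following is the main result. The vectors in it are allowed to depend measurably on $H$.

\begin{theorem}\label{thm:main}
Suppose that Assumptions \ref{ass:W} and \ref{ass:M} hold with $0<\alpha<1$.
\begin{enumerate}[label=(\alph*)]
\item For $\xi\in\R^d$ and $\phi,\psi\in\ell^2(\Z^d)$, we have in probability
\begin{equation}\label{eq:maina}
\lim_{t\to\infty}\big\langle\phi,e^{itH}e^{i\xi\cdot X/t^{1/\alpha}}e^{-itH}\psi\big\rangle
=\big\langle\phi,e^{-c_*|\xi|^\alpha\rho(H)}\psi\big\rangle .
\end{equation}
\item For every unit vector $\psi$ and every bounded continuous function $\varphi$ on $\R^d$, we have in probability
\begin{equation}\label{eq:mainb}
\lim_{t\to\infty}\sum_{x\in\Z^d}\varphi\Big(\frac{x}{t^{1/\alpha}}\Big)|\psi_t(x)|^2
=\int_\R\int_{\R^d}\varphi(u)\,\mathcal K_{c_*\rho(E)}(u)\,du\,d\mu_\psi(E).
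\end{equation}
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} is proved in Section \ref{sec:time}.

\begin{remark}
\begin{enumerate}[label=(\roman*)]
\item The limit in \eqref{eq:mainb} is a probability measure without an atom at the origin. So no part of any wave packet moves on a scale smaller or larger than $t^{1/\alpha}$. This holds for arbitrarily small $W$, even if $M$ itself is localized.
\item The coefficient $c_*\rho(E)$ is the one of a random walk with the golden rule jump rates $2\pi\rho(E)s(x-y)$. Here $\rho$ is the density of states of $H$ itself, and not a mean-field approximation to it. The operator $M$ and the short-range part of $W$ enter only through $\rho$ and $\mu_\psi$. A similar mixture, of Gaussian kernels, occurs for short-range band matrices of diverging width \cite{EK}.
\item For $d=1$ the theorem covers the whole predicted metallic phase. For $d\ge2$ the same limit is plausible for $1\le\alpha<2$, but we do not prove this. We also do not treat non-Gaussian $W$ or several times simultaneously.
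\end{enumerate}
\end{remark}

\subsection{Scaling limit at a fixed energy}

We derive Theorem \ref{thm:main} from a statement about the spatial profile of the Green function.

\begin{theorem}\label{thm:green}
Under the hypotheses of Theorem \ref{thm:main}, the following holds for almost every $E\in\R$. Let $\lambda>0$, $\xi\in\R^d$ and $x,y\in\Z^d$, and put $\eta=\lambda/(2t)$ and $G=G(E+i\eta)$. Then
\begin{equation}\label{eq:green}
\lim_{t\to\infty}\E\,\Big|\,\eta\sum_{a\in\Z^d}e^{i\xi\cdot (a-x)/t^{1/\alpha}}\,\overline{G_{ax}}\,G_{ay}
-\frac{\lambda}{\lambda+c_*\rho(E)|\xi|^\alpha}\,(\im G)_{xy}\Big|^2=0 .
\end{equation}
\end{theorem}

The proof is in Section \ref{sec:green}. It uses a Fourier version of the self-consistent equation for $|G_{xy}|^2$ that was introduced for wide band matrices in \cite{EKYY}. In our setting the diagonal entries of $G$ have fluctuations of order one, and the ergodic theorem takes the place of the local semicircle law.

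\subsection{Gaussian perturbations as shifts of the spectral parameter}\label{sec:idea}

Let $m_\tau(z)=\int(u-z)^{-1}d\mu_\tau(u)$, where $\mu_\tau$ is the free convolution of a measure $\mu_0$ with the semicircle law of variance $\tau$. The subordination relation studied by Biane \cite{Bia} reads
\begin{equation}\label{eq:biane}
m_\tau(z)=m_0\big(z+\tau m_\tau(z)\big).
\end{equation}
In \cite{CKLW} this change of variable carries the local behavior of a matrix near a point $x^*$ over to its Gaussian perturbation. That works as long as $x^*$ corresponds to a real $z$, which is the case up to the critical value $\tau_{\rm cr}=[\int(x^*-u)^{-2}d\mu_0(u)]^{-1}$.

We use the same mechanism above the critical value. Heuristically, a cube with $N$ sites has level spacing $1/N$, so that $\tau_{\rm cr}\approx1/N$. The hopping across the cube is a Gaussian perturbation with $\tau\approx N^{-\alpha/d}$. If $\alpha<d$ this is supercritical, and the perturbation can be traded for a shift of $z$ into the upper half-plane. We repeat this on smaller and smaller cubes until the imaginary part has order one. The trivial bound for the resolvent at that point then propagates back to the real axis, with the following outcome.

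\begin{proposition}\label{prop:moments}
Suppose that Assumptions \ref{ass:W} and \ref{ass:M} hold with $0<\alpha<d$. For $E_0>0$ and $q\ge1$ there are $c,C>0$ such that, for $|E|\le E_0$ and $0<\eta\le1$,
\[
\E f_0(E+i\eta)\ge c,\qquad \E f_0(E+i\eta)^q\le C .
\]
\end{proposition}

This is proved in Section \ref{sec:moments}. An iterated lifting of the spectral parameter was used by von Soosten and Warzel \cite{vSW} for the ultrametric ensemble, a hierarchical analogue of \eqref{eq:H}. They treat the range corresponding to $\alpha<d/2$, assume that the density of states is positive, and lose a small power of $\eta$. For Theorem \ref{thm:green} it is essential that nothing is lost. The difficulty is that the shift on a large cube depends on the perturbations of the smaller cubes. We weaken this dependence by adding a little noise to each shift, a device borrowed from differential privacy and adaptive data analysis \cite{DMNS,DFHPRR}.

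\section{Proof of Proposition \ref{prop:moments}}\label{sec:moments}

\subsection{Preliminaries: damped matrices}

Let $B\subset\Lambda$ be finite sets, let $1_B$ be the coordinate projection, and write $A_B=1_BA1_B$. A matrix $T$ on $\Lambda$ is called \emph{$\gamma$-damped on $B$} if $-\im T$ is positive definite and $-\im T\ge\gamma1_B$. These matrices form a convex set which is invariant under adding Hermitian matrices. For $G=T^{-1}$ we have $\im G=G^*(-\im T)G=G(-\im T)G^*$, and therefore
\begin{equation}\label{eq:ward}
\gamma\|1_BGv\|^2\le\im\langle v,Gv\rangle,\qquad
\gamma\|1_BG^*v\|^2\le\im\langle v,Gv\rangle,\qquad \|G_B\|\le\gamma^{-1}.
\end{equation}

Let $T$ and $T'$ both be $\gamma$-damped on $B$, with inverses $G$ and $G'$. If $T-T'=(T-T')_B$, then differentiation along the segment from $T$ to $T'$ and \eqref{eq:ward} give
\begin{equation}\label{eq:harnack}
|\log\im G_{xx}-\log\im G'_{xx}|\le\gamma^{-1}\|T-T'\| .
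\end{equation}
If $T-T'$ has rank at most $r$, with arbitrary support, then so does $G-G'$, and
\begin{equation}\label{eq:rank}
|\Tr G_B-\Tr G'_B|\le 2r\gamma^{-1}.
\end{equation}

We use two facts about a real function $h$ of a standard Gaussian vector \cite[Theorems 3.20 and 5.6]{BLM}. Its variance is at most $\E|\nabla h|^2$. If it has Lipschitz constant $l$, then $\PP(h\ge\E h+u)\le e^{-u^2/(2l^2)}$ for $u>0$.

\subsection{A single Gaussian perturbation}

A \emph{Gaussian block on $B$ with variance $\sigma^2$} is a Hermitian matrix $U=U_B$ with zero diagonal whose other entries in $B\times B$ are as in Assumption \ref{ass:W}, but with common variance $\sigma^2$. For a deterministic damped matrix $T$ we define
\begin{equation}\label{eq:w}
\bar G(T)=\E(T+U)^{-1},\qquad w(T)=\sigma^2\Tr\bar G(T)_B .
\end{equation}
The next lemma is a finite version of \eqref{eq:biane}. Its proof follows the familiar combination of integration by parts and a variance bound, as in \cite{HT}. What we need is that the error is multiplicative.

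\begin{lemma}\label{lem:step}
Let $T$ be $\gamma$-damped on $B$, and suppose that $\kappa=\sigma/\gamma\le1/4$. Put $\tau=|B|\sigma^2$, $G=(T+U)^{-1}$, $\bar G=\bar G(T)$, $w=w(T)$ and $\tilde G=(T-w1_B)^{-1}$. Then for every $x\in\Lambda$:
\begin{enumerate}[label=(\alph*)]
\item $\PP\big(\im G_{xx}>e^{\sqrt\kappa}\im\bar G_{xx}\big)\le e^{-1/(4\kappa)}$;
\item $|\log\im\bar G_{xx}-\log\im\tilde G_{xx}|\le5\kappa^2$;
\item $|w|\le3\sqrt\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $U$ is a linear function of a standard Gaussian vector, with Lipschitz constant at most $\sqrt2\sigma$ in the Hilbert--Schmidt norm. By \eqref{eq:harnack}, $\log\im G_{xx}$ has Lipschitz constant at most $\sqrt2\kappa$. Its mean is at most $\log\im\bar G_{xx}$ by Jensen's inequality, and (a) follows.

Let $\vartheta=1$ in the real case and $\vartheta=0$ in the complex case. For deterministic $A$ we have
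\[
\mathcal S[A]:=\E\,UAU=\sigma^2\big((\Tr A_B)1_B+\vartheta A_B^{\,t}-(1+\vartheta)\diag A_B\big).
\]
Gaussian integration by parts gives $\E\,UG=-\E\,\mathcal S[G]G$. Taking the expectation of $(T+U)G=1$, we obtain
\begin{equation}\label{eq:Delta}
\bar G-\tilde G=\E\,\tilde G\Delta G,\qquad \Delta=\mathcal S[G]-w1_B .
\end{equation}
The variance bound, applied to real and imaginary parts, and \eqref{eq:ward} show that
\[
\E|\sigma^2\Tr G_B-w|^2\le4\sigma^6\,\E\|(G_B)^2\|_{\HS}^2\le4\sigma^6\gamma^{-3}\,\E\Tr\im G_B=4\sigma^4\gamma^{-3}\im w .
\]
The other terms of $\Delta$ have norm at most $3\sigma^2/\gamma$. Thus $\E\|\Delta\|^2\le18\sigma^4\gamma^{-3}\tilde\gamma$, where $\tilde\gamma=\gamma+\im w$. Now $\Delta=\Delta_B$, and $T-w1_B$ is $\tilde\gamma$-damped on $B$. Hence \eqref{eq:Delta}, \eqref{eq:ward} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:rel}
|\bar G_{xx}-\tilde G_{xx}|\le\Big(\frac{\im\tilde G_{xx}}{\tilde\gamma}\;\E\|\Delta\|^2\;\frac{\im\bar G_{xx}}{\gamma}\Big)^{1/2}
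\le5\kappa^2\big(\im\tilde G_{xx}\im\bar G_{xx}\big)^{1/2}.
\end{equation}
For $r^2=\im\bar G_{xx}/\im\tilde G_{xx}$ this gives $2|\log r|\le|r-r^{-1}|\le5\kappa^2$, which is (b).

Since $\kappa\le1/4$, it follows from (b) and \eqref{eq:rel} that $\im\tilde G_{xx}\le2\im\bar G_{xx}$ and $|\bar G_{xx}|\le2|\tilde G_{xx}|$. For $x\in B$ we also have $|\tilde G_{xx}|^2\le\im\tilde G_{xx}/\im w$ by \eqref{eq:ward}. Therefore $|w|^2\le\sigma^4|B|\sum_{x\in B}|\bar G_{xx}|^2\le8\tau$.
\end{proof}

\subsection{Iteration over the scales}

We fix $z=E+i\eta$ as in Proposition \ref{prop:moments} and condition on $M$. The constants below do not depend on $z$, on the realization of $M$, or on the integer $n$.

Choose $\beta$ with $\alpha<\beta<(d+\alpha)/2$, and for $j\ge1$ let
\[
B_j=[-2^j,2^j]^d\cap\Z^d,\quad \sigma_j^2=c_02^{-j(d+\alpha)},\quad \gamma_j=2^{-j\beta},\quad \tau_j=|B_j|\sigma_j^2,\quad \kappa_j=\sigma_j/\gamma_j .
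\]
By \eqref{eq:s} we can take $c_0>0$ so small that $\sum_{j:\,x,y\in B_j}\sigma_j^2\le s(x-y)$ for all $x,y$. The choice of $\beta$ ensures that
\begin{equation}\label{eq:decay}
\kappa_j,\quad \tau_j,\quad \gamma_{j-1}/\tau_j,\quad (|B_j|\gamma_j)^{-1}\qquad\text{decay exponentially in } j .
\end{equation}
Let $j_0$ be a large constant, in particular such that $\kappa_j\le1/4$ and $\gamma_{j-1}\le\sqrt{\tau_j}$ for $j>j_0$. Take $n>j_0$ with $\gamma_n\le\eta$, and put $\Lambda=B_n$. We can realize the restriction of $W$ to $\Lambda$ as a sum of independent matrices,
\[
W_\Lambda=U_0+\sum_{j=j_0+1}^nU_j ,
\]
where $U_j$ is a Gaussian block on $B_j$ with variance $\sigma_j^2$, and $U_0$ has independent Gaussian entries with the remaining variances. We denote the family of these matrices by $\mathbf U$.

Let $\zeta_j$ be i.i.d.\ complex random variables, independent of $\mathbf U$, with density proportional to $(1+|\zeta|)^{-m}$. The exponent $m>2$ is fixed so large that
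\begin{equation}\label{eq:noise}
\PP(|\zeta_j|>\kappa_j^{-1/2})\le C\gamma_j^{q+1}.
\end{equation}
Starting from $T_n=M_\Lambda+W_\Lambda-z$, we define for $j=n,n-1,\dots,j_0+1$,
\begin{equation}\label{eq:rec}
w_j=w(T_j-U_j),\qquad \omega_j=w_j+\kappa_j\gamma_j\zeta_j,\qquad T_{j-1}=T_j-U_j-\hat\omega_j1_{B_j}.
\end{equation}
At step $j$ the functions \eqref{eq:w} are taken with $B=B_j$ and $\sigma=\sigma_j$, and $\hat\omega_j$ is the point nearest to $\omega_j$ in the rectangle
\[
R_j=\{\omega:\ |\re\omega|\le4\sqrt{\tau_j},\ \ \gamma_{j-1}\le\im\omega\le4\sqrt{\tau_j}\}.
\]
By construction $T_j$ is always $\gamma_j$-damped on $B_j$. Both $T_j$ and $w_j$ are deterministic functions of $\mathbf U$ and $(\omega_i)_{i>j}$. We write $F_j=\im(T_j^{-1})_{00}$, and we call step $j$ \emph{good} if
\begin{equation}\label{eq:good}
F_j\le e^{\sqrt{\kappa_j}}\im\bar G(T_j-U_j)_{00},\qquad \im w_j\ge2\gamma_{j-1},\qquad |\zeta_j|\le\kappa_j^{-1/2}.
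\end{equation}

\begin{lemma}\label{lem:good}
If $j_0$ is large enough, then step $j$ is good with probability at least $1-C\gamma_j^{q+1}$.
\end{lemma}

We postpone the proof to Section \ref{sec:good} and first deduce the upper bound in Proposition \ref{prop:moments}. At a good step, $|\omega_j-w_j|\le\sqrt{\kappa_j}\gamma_j\le\gamma_{j-1}$. Together with Lemma \ref{lem:step}(c) this shows that $\omega_j\in R_j$, so $\hat\omega_j=\omega_j$. We apply Lemma \ref{lem:step}(b), and then \eqref{eq:harnack} to replace $w_j$ by $\omega_j$. This gives
\[
F_j\le\exp\big(2\sqrt{\kappa_j}+5\kappa_j^2\big)\,F_{j-1}.
\]
The product of these factors over all $j\geq1$ is a finite constant $C'$. If all steps $j>l$ are good, then $F_n\le C'F_l\le C'/\gamma_l$. Hence
\[
\PP(F_n>C'/\gamma_l)\le C\gamma_l^{q+1}\quad\text{for } j_0\le l<n,\qquad\text{and}\qquad F_n\le1/\gamma_n .
\]
It follows that $\E F_n^q\le C$. Since $F_n\to f_0(z)$ as $n\to\infty$ by Appendix \ref{sec:sa}, we obtain $\E f_0(z)^q\le C$.

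\subsection{Proof of Lemma \ref{lem:good}}\label{sec:good}

Consider a finite family of independent centered Hermitian Gaussian matrices on $\Lambda$, each with independent entries. By \emph{row $x$} we mean all entries, of all members of the family, that have an index equal to $x$. A law $\Q$ for the family is called \emph{$C_0$-regular} if it has a positive density with respect to the Gaussian law, and this density changes at most by a factor $C_0$ when a single row is changed. We need a version of Wegner's lower bound \cite{Weg} that holds for all regular laws.

\begin{lemma}\label{lem:lower}
Let $U$ be the sum of some members of the family, and suppose that under the Gaussian law $\E|U_{xy}|^2\le s(x-y)$, with equality for $x=y$. Let $\Omega$ be a deterministic diagonal matrix with $\im\Omega>0$ and $\|\Omega\|\le C_1$. If $\Q$ is $C_0$-regular, then
\[
\E_\Q\im\big((M_\Lambda+U-\Omega)^{-1}\big)_{xx}\ge c\qquad\text{for all } x\in\Lambda,
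\]
where $c>0$ depends only on $C_0$, $C_1$, $C_M$ and $s$.
\end{lemma}

The proof is in Section \ref{sec:lower}. Taking $U=W_\Lambda$, $\Omega=z$ and the Gaussian law, and letting $\Lambda\uparrow\Z^d$, we obtain the lower bound in Proposition \ref{prop:moments}.

\begin{proof}[Proof of Lemma \ref{lem:good}]
The third condition in \eqref{eq:good} is covered by \eqref{eq:noise}. For the other two we condition on $(\omega_i)_{i>j}$. By \eqref{eq:rec} and Bayes' formula, the conditional law $\Q$ of $\mathbf U$ has a density with respect to the Gaussian law that is proportional to
\[
\Phi(\mathbf U)=\prod_{i=j+1}^n\Big(1+\frac{|\omega_i-w_i|}{\kappa_i\gamma_i}\Big)^{-m}.
\]
Suppose that we change $\mathbf U$, keeping all $\omega_i$ fixed, in such a way that each $T_i-U_i$ changes by a matrix of rank at most $r$. By \eqref{eq:rank}, $w_i$ changes by at most $2r\sigma_i^2/\gamma_i=2r\kappa_i^2\gamma_i$. So $\Phi$ changes at most by the factor
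\begin{equation}\label{eq:factor}
\prod_{i\ge1}(1+2r\kappa_i)^m .
\end{equation}

A change of $U_j$ has $r\le|B_j|$, and then \eqref{eq:factor} is at most $e^{Cj^2}$ by \eqref{eq:decay}. Thus under $\Q$, given the other members of $\mathbf U$, the law of $U_j$ is at most $e^{Cj^2}$ times its Gaussian law. Under this conditioning $T_j-U_j$ is deterministic. By Lemma \ref{lem:step}(a), the first condition in \eqref{eq:good} fails with probability at most $\exp(Cj^2-1/(4\kappa_j))\le C\gamma_j^{q+1}$.

A change of one row has $r\le2$. So $\Q$ is $C_0$-regular, with a constant $C_0$ that does not depend on $j_0$. We now adapt the exponential tilting that is used for the upper tail in \cite[Theorem 2.2]{vSW}. Let
\[
Y=\gamma_j\sum_{x\in B_j}\im\bar G(T_j-U_j)_{xx}=\gamma_j\sigma_j^{-2}\im w_j .
\]
By \eqref{eq:rank}, a change of one row changes $Y$ by at most $4$. For $0\le\theta\le1$, the law $\Q_\theta$ proportional to $e^{-\theta Y}\Q$ is therefore $e^4C_0$-regular. It remains so if we adjoin an independent Gaussian copy $U_j'$ of $U_j$ to the family. The matrix $\bar G(T_j-U_j)$ is the average over $U_j'$ of $(M_\Lambda+U-\Omega)^{-1}$, where
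\[
U=U_0+\sum_{j_0<i<j}U_i+U_j',\qquad \Omega=z+\sum_{i>j}\hat\omega_i1_{B_i},\qquad \|\Omega\|\le E_0+1+6\sum_{i\ge1}\sqrt{\tau_i}.
\]
Lemma \ref{lem:lower} gives, with $c$ independent of $j_0$,
\[
-\frac{d}{d\theta}\log\E_\Q e^{-\theta Y}=\E_{\Q_\theta}Y\ge c\gamma_j|B_j| .
\]
We integrate over $\theta\in[0,1]$ and use Markov's inequality. It follows that $Y\ge c\gamma_j|B_j|/2$, that is $\im w_j\ge c\tau_j/2$, except with probability $e^{-c\gamma_j|B_j|/2}\le C\gamma_j^{q+1}$. Finally $c\tau_j/2\ge2\gamma_{j-1}$ for $j>j_0$ if $j_0$ is large, by \eqref{eq:decay}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:lower}}\label{sec:lower}

Let $\E_y$ denote integration over row $y$ with respect to the Gaussian law. Regularity implies that for every function $h\ge0$,
\begin{equation}\label{eq:regular}
C_0^{-1}\,\E_\Q\E_yh\le\E_\Q h\le C_0\,\E_\Q\E_yh .
\end{equation}
Let $A$ be the matrix $M_\Lambda+U-\Omega$ with row and column $x$ removed, and let $S=\diag(s(x-y))_{y\ne x}$. For $\varepsilon\ge0$ put
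\[
R^\varepsilon=(A-i\varepsilon S)^{-1},\qquad K^\varepsilon=S^{1/2}R^\varepsilon S^{1/2},\qquad K=K^0 .
\]
We first show that $K$ is bounded with good probability. Fix $\theta$ with $d/(d+\alpha)<\theta<1$. We have $R^\varepsilon_{yy}=(U_{yy}-\zeta)^{-1}$, where $\im\zeta>0$ and $\zeta$ does not involve $U_{yy}$. So \eqref{eq:regular} gives $\E_\Q\im R^\varepsilon_{yy}\le C$ and $\E_\Q|R^\varepsilon_{yy}|^\theta\le C$. Since $\sum_ys(y)^\theta<\infty$, we find
\begin{equation}\label{eq:Kbounds}
\E_\Q\Tr\im K^\varepsilon\le C,\qquad \E_\Q\Big(\sum_y|K_{yy}|\Big)^\theta\le C .
\end{equation}
Next, $K^\varepsilon=(K^{-1}-i\varepsilon)^{-1}$, so $\varepsilon\|K^\varepsilon\|_{\HS}^2\le\Tr\im K^\varepsilon$ by \eqref{eq:ward}. Hence $\varepsilon\|K^\varepsilon\|_{\HS}\le1/2$ except with $\Q$-probability $C\varepsilon$. On this event $K=(1+i\varepsilon K^\varepsilon)^{-1}K^\varepsilon$ satisfies $\|K\|_{\HS}\le1/\varepsilon$. (For weak $L^1$ bounds of this kind, compare \cite{AENSS}.) Together with \eqref{eq:Kbounds}, this shows that for some constant $C_2$ the event
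\[
\mathcal A=\Big\{\|K\|_{\HS}+\sum_y|K_{yy}|\le C_2\Big\}
\]
has $\Q(\mathcal A)\ge1/2$. This event does not involve row $x$.

By the Schur complement formula, the entry in the lemma is $(U_{xx}-\zeta)^{-1}$, where
\[
\zeta=\Omega_{xx}-M_{xx}+\langle v,Kv\rangle,\qquad v_y=\frac{M_{yx}+U_{yx}}{\sqrt{s(x-y)}},\qquad \im\zeta>0.
\]
Under $\E_x$ the vector $v$ has a mean of bounded norm and independent Gaussian coordinates of variance at most $1$. The off-diagonal part of the quadratic form has second moment at most $C\|K\|_{\HS}^2$, and the diagonal part has first absolute moment at most $C\sum_y|K_{yy}|$. On $\mathcal A$ we therefore have $|\zeta|\le C_3$ with $\E_x$-probability at least $1/2$. For such $\zeta$, the average of $\im(U_{xx}-\zeta)^{-1}$ over $U_{xx}$ is bounded below by a positive constant, because it is a Poisson integral of a positive continuous density. The first inequality in \eqref{eq:regular} finishes the proof of Lemma \ref{lem:lower}, and with it that of Proposition \ref{prop:moments}. \qed

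\section{Proof of Theorem \ref{thm:green}}\label{sec:green}

From now on $0<\alpha<1$, and $\|\cdot\|_q$ is the norm in $L^q(\PP)$.

\subsection{Splitting of the resolvent identity}

Poisson integrals of finite measures have boundary values almost everywhere. By Fubini's theorem, for almost every $E$ the limits $f_a^+=\lim_{\eta\downarrow0}f_a(E+i\eta)$ exist almost surely, and $\E f_0(E+i\eta)\to\pi\rho(E)$. We fix such an $E$. By Proposition \ref{prop:moments},
\begin{equation}\label{eq:boundary}
\lim_{\eta\downarrow0}\|f_a(E+i\eta)-f_a^+\|_q=0\quad\text{for all } q<\infty,\qquad \E f_a^+=\pi\rho(E).
\end{equation}
Constants may now depend on $E$, $\lambda$ and $\xi$. We put
\[
L=t^{1/\alpha},\qquad k=\xi/L,\qquad \eta=\tfrac12\lambda L^{-\alpha},\qquad z=E+i\eta,\qquad \theta=c_*\rho(E)|\xi|^\alpha ,
\]
and $f_a=f_a(z)$. For an operator $A$ let $A^k=e^{-ik\cdot X}Ae^{ik\cdot X}$, so that $A^k_{ab}=e^{ik\cdot(b-a)}A_{ab}$. With
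\[
F=(G^*)^k=(H^k-\bar z)^{-1},
\]
the first term in \eqref{eq:green} is $\eta(FG)_{xy}$. Formally $G-F=F(2i\eta+H^k-H)G$. We will show that the Gaussian perturbation $W^k-W$ in this identity acts, once more, as a scalar shift. Define the diagonal operator $D$ and the remainder $\mathcal E$ by
\begin{equation}\label{eq:D}
D_a=2i\sum_bs(a-b)\big(1-e^{ik\cdot(b-a)}\big)f_b,\qquad
G-F=F(2i\eta+M^k-M+D)G+\mathcal E .
\end{equation}

\begin{proposition}\label{prop:split}
As $t\to\infty$, we have
\begin{enumerate}[label=(\alph*)]
\item $\|\mathcal E_{xy}\|_2\to0$, and
\item $\|(F(D-i\theta/t)G)_{xy}\|_2\to0$.
\end{enumerate}
\end{proposition}

Theorem \ref{thm:green} follows from this. Indeed, $|k|/\eta\to0$ because $\alpha<1$. Since $\|M^k-M\|\le C|k|$, we have $|(F(M^k-M)G)_{xy}|\le C|k|\eta^{-1}\sqrt{f_xf_y}$. Moreover $|(G-F-2i\im G)_{xy}|\le|k||x-y|/\eta$. So \eqref{eq:D} becomes
\[
2i(\im G)_{xy}=\frac it(\lambda+\theta)(FG)_{xy}+o(1)\qquad\text{in } L^2(\PP),
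\]
which is \eqref{eq:green}.

\subsection{Preliminaries}

We introduce the symmetric kernels
\[
\sT_{ab}=\eta\big(|G_{ab}|^2+|G_{ba}|^2\big),\qquad p_{ab}=\eta^{-1}s(a-b)\big|1-e^{ik\cdot(b-a)}\big| .
\]
By Ward's identity $\im G=\eta G^*G=\eta GG^*$, and because $\alpha<1$,
\begin{equation}\label{eq:rowsums}
\sum_b\sT_{ab}=2f_a,\qquad \sum_bp_{ab}\le CL^\alpha\sum_{b\ne0}|b|^{-d-\alpha}\min(1,|b|/L)\le C .
\end{equation}
A \emph{stationary field} is a family $h=(h_a)$ in which $h_a$ is a fixed function of the translate of $(M,W)$ by $a$. We write $\|h\|_q=\|h_0\|_q$. The kernels $p$ and $\sT$ map stationary fields to stationary fields.

\begin{lemma}\label{lem:kernels}
Let $q\ge1$ and $\delta=(1-\alpha)(1-\alpha/d)>0$, and let $L$ be large.
\begin{enumerate}[label=(\alph*)]
\item For a stationary field $h\ge0$ we have $\|ph\|_q\le C\|h\|_q$ and $\|\sT h\|_q\le C_q\|h\|_{4q}$.
\item There are stationary fields $g,\tilde g$ with $\|g\|_q+\|\tilde g\|_q\le C_q\log L$ such that, for all $a,y$,
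\[
\eta^{-1}(p\sT)_{ay}\le L^{-\delta}\,\tilde g_a\,g_y .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The bound for $p$ is immediate from \eqref{eq:rowsums}. By H\"older's inequality, $(\sT h)_0^q\le(2f_0)^{q-1}\sum_a\sT_{0a}h_a^q$. By stationarity and the symmetry of $\sT$, we have $\E\sum_a\sT_{0a}h_a^{2q}=\E\,2f_0h_0^{2q}$. The Cauchy--Schwarz inequality now gives
\[
\E(\sT h)_0^q\le\big(\E(2f_0)^{2q-1}\big)^{1/2}\big(\E\,2f_0h_0^{2q}\big)^{1/2},
\]
and (a) follows from Proposition \ref{prop:moments}.

For (b), let
\[
g_a=1+f_a+\int_\eta^1f_a(E+iu)\,\frac{du}u .
\]
Then $\|g\|_q\le C_q\log L$ by Proposition \ref{prop:moments}. At $E+iu$ we have $|\partial_zG_{ab}|=|(G^2)_{ab}|\le u^{-1}\sqrt{f_a(E+iu)f_b(E+iu)}$. Integrating from $u=1$ to $u=\eta$, we find $|G_{ab}|^2\le g_ag_b$. Put $\ell=L^{\alpha/d}$. From $p_{ab}\le CL^{\alpha-1}|a-b|^{1-d-\alpha}$ we get
\[
\sum_{b:\,|b-a|\le\ell}p_{ab}\le C(\ell/L)^{1-\alpha}=CL^{-\delta},\qquad
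\sup_{b:\,|b-a|>\ell}p_{ab}\le CL^{-\delta}\ell^{-d}\le CL^{-\delta}\eta .
\]
We use $\sT_{by}\le2\eta g_bg_y$ for $|b-a|\le\ell$, and \eqref{eq:rowsums} for the other $b$. This proves (b) with $\tilde g_a=C+2L^\delta\sum_{|b-a|\le\ell}p_{ab}g_b$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:split}(a)}

We claim that
\begin{equation}\label{eq:claim}
\E|\mathcal E_{xy}|^2\le C\,\E\Big[\eta^{-1}(\sT p\sT)_{xy}+\eta^{-1}(\sT p\sT p\sT)_{xy}+(\sT h)_x^2+(\sT h)_y^2\Big],
\end{equation}
where $h_a=\sum_bp_{ab}(\sT_{ab}/\eta)^{1/2}$ and $C$ is an absolute constant. It is enough to prove this with $H$ restricted to a finite cube $\Lambda$. Indeed, as $\Lambda\uparrow\Z^d$ the resolvents and their adjoints converge strongly, by Appendix \ref{sec:sa}. So $D$ converges strongly, and each row of $\sT$ converges in $\ell^1$. For fixed $\eta$ all quantities have deterministic bounds, and dominated convergence applies to both sides.

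In finite volume the resolvent identity gives $\mathcal E=F(W^k-W-D)G$. Write the off-diagonal part of $W$ as $\sum_\nu\chi_\nu E_\nu$, with independent standard real Gaussians $\chi_\nu$. Each Hermitian matrix $E_\nu$ is supported on two entries $(a,b)$ and $(b,a)$. Each pair $\{a,b\}$ carries one index $\nu$ in the real case and two in the complex case. For $a\ne b$ we have
\begin{equation}\label{eq:cov}
\sum_\nu(E_\nu)_{ab}(E_\nu)_{a'b'}=s(a-b)\big(\delta_{ab'}\delta_{ba'}+\vartheta\,\delta_{aa'}\delta_{bb'}\big).
\end{equation}
Put $V_\nu=E_\nu^k-E_\nu$ and $u_\nu=(FV_\nu G)_{xy}$, and let $\partial_\mu=\partial/\partial\chi_\mu$. Then $(F(W^k-W)G)_{xy}=\sum_\nu\chi_\nu u_\nu$, and
\begin{equation}\label{eq:deriv}
\partial_\mu u_\nu=-(FE^k_\mu FV_\nu G)_{xy}-(FV_\nu GE_\mu G)_{xy}.
\end{equation}
We set $\mu=\nu$, sum over $\nu$, and insert \eqref{eq:cov}. The first term of \eqref{eq:cov} contributes
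\[
\sum_aF_{xa}G_{ay}\sum_bs(a-b)\big(1-e^{ik\cdot(b-a)}\big)(G_{bb}-F_{bb})=(FDG)_{xy},
\]
since $F_{bb}=\overline{G_{bb}}$. Denote the contribution of the second term by $\mathcal C$. Both $|F_{ab}|^2$ and $|G_{ab}|^2$ are at most $\sT_{ab}/\eta$, so
\[
|\mathcal C|\le2\sum_{a,b}p_{ab}\big(\sT_{xa}\sT_{by}\big)^{1/2}\big(\sT_{ab}/\eta\big)^{1/2}\le(\sT h)_x+(\sT h)_y .
\]
We have shown that $\mathcal E_{xy}=\mathcal C+\mathcal R$, where $\mathcal R=\sum_\nu(\chi_\nu u_\nu-\partial_\nu u_\nu)$.

The $u_\nu$ are smooth and bounded, with bounded derivatives. Two Gaussian integrations by parts give the standard identity \cite[Section 1.3]{Nua}
\begin{equation}\label{eq:sko}
\E|\mathcal R|^2=\E\sum_\nu|u_\nu|^2+\E\sum_{\mu,\nu}\partial_\mu u_\nu\,\overline{\partial_\nu u_\mu}.
\end{equation}
If $\nu$ belongs to the pair $\{a,b\}$, let $s_\nu=s(a-b)$ and $\epsilon_\nu=|1-e^{ik\cdot(b-a)}|\le2$, so that $\epsilon_\nu s_\nu=\eta p_{ab}$. The first sum in \eqref{eq:sko} is then at most $C\eta^{-1}(\sT p\sT)_{xy}$. By \eqref{eq:deriv} we have $|\partial_\mu u_\nu|\le\epsilon_\nu N_{\mu\nu}$, where
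\[
N_{\mu\nu}=\Big(\frac{s_\mu s_\nu}{\eta^3}\Big)^{1/2}\sum\Big[\big(\sT_{xa'}\sT_{b'a}\sT_{by}\big)^{1/2}+\big(\sT_{xa}\sT_{ba'}\sT_{b'y}\big)^{1/2}\Big].
\]
The sum runs over the two orientations $(a,b)$ of $\nu$ and the two orientations $(a',b')$ of $\mu$. Since $N_{\mu\nu}=N_{\nu\mu}$, the second sum in \eqref{eq:sko} is bounded in absolute value by
\[
\sum_{\mu,\nu}\epsilon_\mu\epsilon_\nu N_{\mu\nu}^2\le C\eta^{-1}(\sT p\sT p\sT)_{xy}.
\]
This proves \eqref{eq:claim}.

We return to infinite volume. Lemma \ref{lem:kernels}(b) gives
\[
\eta^{-1}(\sT p\sT)_{xy}\le L^{-\delta}g_y\,(\sT\tilde g)_x,\qquad
\eta^{-1}(\sT p\sT p\sT)_{xy}\le L^{-\delta}g_y\,(\sT p\sT\tilde g)_x .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:rowsums}, also $h_a^2\le C\eta^{-1}(p\sT)_{aa}\le CL^{-\delta}\tilde g_ag_a$. Inserting these bounds in \eqref{eq:claim} and using Lemma \ref{lem:kernels}(a), we conclude that $\E|\mathcal E_{xy}|^2\le CL^{-\delta}(\log L)^2$. \qed

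\subsection{Proof of Proposition \ref{prop:split}(b)}

Let now $h_a=\eta^{-1}|D_a-i\theta/t|$. This is a stationary field, and the entry to be estimated is at most $(\sT h)_x+(\sT h)_y$ in absolute value. By Lemma \ref{lem:kernels}(a) it suffices to show that $\|h\|_8\to0$. This means that
\begin{equation}\label{eq:erg}
\sum_br_L(b)f_b\to\frac\theta2\quad\text{in } L^8(\PP),\qquad\text{where } r_L(b)=L^\alpha s(b)\big(1-e^{i\xi\cdot b/L}\big).
\end{equation}
By \eqref{eq:s}, the functions $u\mapsto L^dr_L(\lfloor Lu\rfloor)$ on $\R^d$ converge for $u\ne0$ to $s_\infty|u|^{-d-\alpha}(1-e^{i\xi\cdot u})$. They are dominated by $C|u|^{-d-\alpha}\min(1,|u|)$, which is integrable since $\alpha<1$. So they converge in $L^1(\R^d)$. Consequently, for every fixed $e\in\Z^d$,
\begin{equation}\label{eq:weights}
\sum_b|r_L(b)|\le C,\qquad \sum_br_L(b)\to\frac{c_*|\xi|^\alpha}{2\pi},\qquad \sum_b|r_L(b+e)-r_L(b)|\to0 .
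\end{equation}
By \eqref{eq:boundary} and the first property, we may replace $f_b$ by $f_b^+$ in \eqref{eq:erg}. By the third property, we may then replace $f_b^+$ by the average of $f^+$ over a cube of fixed side $R$ around $b$. The mean ergodic theorem says that this average tends to $\E f_0^+=\pi\rho(E)$ in $L^8(\PP)$ as $R\to\infty$. The first two properties in \eqref{eq:weights} now give \eqref{eq:erg}. This completes the proof of Proposition \ref{prop:split} and of Theorem \ref{thm:green}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:time}

We keep the notation $k=\xi/t^{1/\alpha}$, and for $u\ge0$ we put
\[
Y_t(u)=e^{iutH^k}e^{-iutH}=e^{-ik\cdot X}e^{iutH}e^{ik\cdot X}e^{-iutH},\qquad Y(u)=e^{-uc_*|\xi|^\alpha\rho(H)} .
\]

\subsection{Convergence of Laplace transforms}

Let $\lambda>0$ and $\eta=\lambda/(2t)$. Since $G(z)=i\int_0^\infty e^{-iu(H-z)}du$, Plancherel's theorem gives
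\[
\lambda\int_0^\infty e^{-\lambda u}\,Y_t(u)_{xy}\,du=\frac1\pi\int_\R\eta\,(FG)_{xy}\,dE .
\]
Put $\phi_\lambda(E)=\lambda/(\lambda+c_*\rho(E)|\xi|^\alpha)$, and let $P_\eta$ be the Poisson kernel. The function
\[
E\mapsto\E\,\big|\eta(FG)_{xy}-\phi_\lambda(E)(\im G)_{xy}\big|
\]
tends to zero almost everywhere by Theorem \ref{thm:green}. It is bounded by $\E(f_x+f_y)=2\pi P_\eta*\rho$, which converges in $L^1(\R)$. Hence its integral tends to zero. Furthermore $\pi^{-1}\int\phi_\lambda\im G\,dE=(P_\eta*\phi_\lambda)(H)$, and
\[
\E\big\|(P_\eta*\phi_\lambda-\phi_\lambda)(H)\delta_y\big\|^2=\int|P_\eta*\phi_\lambda-\phi_\lambda|^2\rho\,dE\to0 .
\]
As $\phi_\lambda(H)=\lambda\int_0^\infty e^{-\lambda u}Y(u)\,du$, we have proved that
\begin{equation}\label{eq:laplace}
\lim_{t\to\infty}\E\,\Big|\int_0^\infty v(u)\big(Y_t(u)-Y(u)\big)_{xy}\,du\Big|=0
\end{equation}
for $v(u)=e^{-\lambda u}$. These functions span a dense subspace of $L^1(0,\infty)$, and $Y_t(u)$ and $Y(u)$ are contractions. So \eqref{eq:laplace} holds for all $v\in L^1(0,\infty)$.

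\subsection{Removal of the time average}

Call a bounded random operator $A$ covariant if translating $(M,W)$ translates its matrix entries. Put $\|A\|_*^2=\E\sum_a|A_{a0}|^2$. Stationarity gives $\|A\|_*=\|A^*\|_*$, so this norm is invariant under left and right multiplication by covariant unitaries. The groups generated by $H$ and $H^k$ are covariant. Therefore
\[
\|Y_t(u+h)-Y_t(u)\|_*=\|Y_t(h)-1\|_*=:n_t(h),\qquad n_t(h)^2=2-2\re\E\,Y_t(h)_{00}.
\]
In particular $n_t(h)\le n_t(u+h)+n_t(u)$. Averaging over $0\le u\le1/\lambda$, we get
\[
\sup_{0\le h\le1/\lambda}n_t(h)\le2\lambda\int_0^{2/\lambda}n_t(u)\,du\le C\Big(\lambda\int_0^\infty e^{-\lambda u}n_t(u)^2\,du\Big)^{1/2},
\]
with an absolute constant $C$. By \eqref{eq:laplace}, the expression in parentheses tends to $2\int(1-\phi_\lambda)\rho\,dE$ as $t\to\infty$, and this tends to zero as $\lambda\to\infty$.

We now use \eqref{eq:laplace} with $v=\lambda1_{[1,1+1/\lambda]}$, and let first $t\to\infty$ and then $\lambda\to\infty$. Since $Y$ is norm continuous, it follows that $\E|(Y_t(1)-Y(1))_{xy}|\to0$. As $e^{ik\cdot x}\to1$, this is \eqref{eq:maina} for $\phi=\delta_x$ and $\psi=\delta_y$. General vectors are treated by truncating them to a large cube, because both operators in \eqref{eq:maina} are contractions. This proves part (a).

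For $\phi=\psi$, the two sides of \eqref{eq:maina} are the characteristic functions of the random probability measures on the two sides of \eqref{eq:mainb}. By bounded convergence, their difference tends to zero in $L^1(\PP\otimes e^{-|\xi|^2}d\xi)$. So every sequence of times tending to infinity has a subsequence along which, almost surely, the characteristic functions converge for almost every $\xi$. This implies vague convergence of the measures, and hence weak convergence, because the limit has total mass one. Part (b) follows. \qed

\appendix

\section{Self-adjointness and finite volume approximation}\label{sec:sa}

For completeness we include a standard trace argument; see \cite{PF} for the general theory. Since $\sum_xs(x)<\infty$, we have $\E\|H\delta_0\|^2<\infty$. So $H$ is almost surely a symmetric operator on the finitely supported vectors. Fix a sign, and let $\Pi$ be the projection onto the orthogonal complement of $\{(H\pm i)\delta_x:x\in\Z^d\}$. It is measurable and covariant, and
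\[
\sum_y\Pi_{0y}H_{y0}=\mp i\,\Pi_{00}.
\]
We have $\E\sum_y|\Pi_{0y}H_{y0}|\le\E\|H\delta_0\|<\infty$. Stationarity shows that $\E\,\Pi_{0y}H_{y0}$ is the complex conjugate of $\E\,\Pi_{0,-y}H_{-y,0}$. Thus the left-hand side has a real expectation, which forces $\E\,\Pi_{00}=0$. Hence $\Pi=0$ almost surely for both signs, and $H$ is essentially self-adjoint.

As $\Lambda\uparrow\Z^d$, the operators $1_\Lambda H1_\Lambda$ converge to $H$ on the finitely supported vectors, which form a core. Their resolvents therefore converge strongly to that of $H$ at every non-real point.

\end{document}
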